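\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}{Question}

\def\RR{\mathbb R}\def\TT{\mathbb T}\def\ZZ{\mathbb Z}
\def\cF{\mathcal F}\def\cW{\mathcal W}
\def\e{\varepsilon}\def\supp{\operatorname{supp}}

\begin{document}

\title{The Dirac--Lebesgue dichotomy for one-dimensional center foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if an accessible, conservative, dynamically coherent partially hyperbolic diffeomorphism has one-dimensional center and zero center exponent, then the disintegration of volume along the center foliation is atomic or Lebesgue. Nothing is assumed about the center leaves. The main tool is an invariance principle valid for every non-hyperbolic ergodic measure whose center disintegration is not atomic. In dimension three we remove the assumptions on the exponent and on coherence: among accessible maps, the derived from Anosov ones are the only exceptions to the dichotomy and rigidity theorem of Avila, Viana and Wilkinson.

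\smallskip
\noindent{\bf Mathematics Subject Classification (2020).} 37D30, 37C40, 37A05.\\
{\bf Keywords.} Partial hyperbolicity, center foliation, disintegration, invariance principle, rigidity.
\end{abstract}

\section{Introduction}
\subsection{Background}

The strong foliations of a smooth partially hyperbolic diffeomorphism are absolutely continuous, but the center foliation need not be. There are open sets of conservative examples in which a set of full volume meets each center leaf in finitely many points \cite{SW,RW}. Avila, Viana and Wilkinson \cite{AVW1,AVW2} discovered that in two important classes nothing lies between these two extremes. For perturbations of time-one maps of geodesic flows, and for accessible maps whose center leaves are circles, the center disintegration of volume is atomic or Lebesgue. In the Lebesgue case the map commutes with a flow along the center.

The hard case of this dichotomy is that of zero center exponent. It is treated with the \emph{invariance principle} \cite{Le,AV,ASV,TY}, which says that the center conditional measures are then invariant under the stable and unstable holonomies. The known versions of the principle require that the dynamics does not stretch center arcs indefinitely. The most general hypothesis of this kind that we know is the quasi-isometric center of Crovisier and Poletti \cite{CP}. It is also the setting of the recent works \cite{Le2,To}, and the classification of center measures in \cite{EPV} assumes a neutral center.

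This hypothesis fails for derived from Anosov (DA) diffeomorphisms of $\TT^3$, that is, those homotopic to a hyperbolic automorphism. It also fails for the anomalous examples on unit tangent bundles of \cite{BGP,BGHP}. For DA maps the dichotomy itself is false \cite{V,VY}. Tahzibi and Zhang \cite{TZ} proved, by means of the semiconjugacy to the linear model, that a DA map with zero center exponent always has atomic disintegration. They deduced that the continuous invariant family of center measures provided by \cite{CP} may fail to exist once the center is not quasi-isometric.

Two problems remain. Is there an invariance principle which needs no control of the center leaves? And how far does the dichotomy extend? We solve the first problem for one-dimensional center. We solve the second in every dimension when the center exponent vanishes, and in dimension three for every exponent.

\subsection{Statement of the results}

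Throughout, $M$ is a closed connected manifold and $f$ is \emph{partially hyperbolic with one-dimensional center}. Thus there is a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s$ uniformly contracted, $E^u$ uniformly expanded and $\dim E^c=1$. We assume that $E^c$ is oriented and that $f$ preserves the orientation. This can be arranged by passing to a double cover or to $f^2$. The center exponent of an ergodic measure $\nu$ is $\lambda^c(\nu)=\int\log\|Df|_{E^c}\|\,d\nu$.

The map $f$ is \emph{accessible} if any two points are joined by an $su$-path, that is, a finite concatenation of arcs in leaves of the strong foliations $\cF^s$ and $\cF^u$. It is \emph{dynamically coherent} if there are invariant foliations $\cF^{cs}$ and $\cF^{cu}$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. Their intersection $\cF^c$ is then the orbit foliation of a continuous unit speed flow $\varphi$. Using the parametrization $t\mapsto\varphi_t x$, we regard the conditional measure of $\nu$ on $\cF^c(x)$ as a Radon measure $\nu_x$ on $\RR$, defined up to a constant factor. We write $\propto$ for equality up to such a factor.

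\begin{theoremalph}[Invariance principle]\label{t.A}
Let $f$ be a $C^1$ dynamically coherent partially hyperbolic diffeomorphism with one-dimensional center, and let $\nu$ be an ergodic measure with $\lambda^c(\nu)=0$. There is a set $X$ of full measure for which one of the following holds.
\begin{enumerate}
\item The disintegration is atomic. The set $X$ meets every center leaf in a discrete subset of the leaf, and all atoms of a leaf have the same mass.
\item The measures $\nu_x$ have no atoms. Whenever $x,y\in X$ lie on the same stable or unstable leaf, the holonomy from $\cF^c(x)$ to $\cF^c(y)$ extends to a homeomorphism $H:\RR\to\RR$, and $H_*\nu_x\propto\nu_y$.
\end{enumerate}
\end{theoremalph}

\begin{theoremalph}[Dichotomy]\label{t.B}
Let $f$ be a $C^2$ accessible, dynamically coherent partially hyperbolic diffeomorphism with one-dimensional center, preserving a smooth volume $m$. If $\lambda^c(m)=0$, then one of the following holds.
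\begin{enumerate}
\item The center disintegration of $m$ is atomic.
\item There is a continuous function $\rho:M\times\RR\to(0,\infty)$ such that $m_x\propto\rho(x,t)\,dt$ for almost every $x$. At every point, the measures $\rho(x,t)\,dt$ are invariant up to a factor under $f$ and under the stable and unstable holonomies.
\end{enumerate}
\end{theoremalph}

A three-dimensional partially hyperbolic diffeomorphism may be incoherent. It still has center leaves, which may merge. Almost every point lies on only one of them, so the center disintegration of volume makes sense (Section~\ref{s.dim3}).

\begin{theoremalph}[Dimension three]\label{t.C}
Let $f$ be a $C^\infty$ accessible partially hyperbolic diffeomorphism of a closed $3$-manifold, preserving a smooth volume $m$. Up to a finite cover and an iterate, one of the following holds.
\begin{enumerate}
\item The center disintegration of $m$ is atomic, and a set of full volume meets every center leaf in a discrete subset of the leaf.
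\item $f$ commutes with a smooth $m$-preserving circle action whose orbits are the center leaves.
\item $f$ is the time-one map of a smooth $m$-preserving Anosov flow.
\item $f$ is a DA diffeomorphism of $\TT^3$ and $\lambda^c(m)\neq0$.
\end{enumerate}
\end{theoremalph}

\begin{Corollary}\label{c.nonsolv}
Let $M$ be a closed $3$-manifold whose fundamental group is not virtually solvable. Every smooth conservative partially hyperbolic diffeomorphism of $M$ has atomic center disintegration, unless a finite lift of an iterate is the time-one map of a smooth Anosov flow.
\end{Corollary}

\begin{Remark}
\begin{enumerate}
\item The examples of \cite{V,VY} show that the hypothesis on the exponent in Theorem~\ref{t.B} and the last item of Theorem~\ref{t.C} cannot be omitted.
\item Theorems~\ref{t.A} and~\ref{t.B} use no classification. We prove Theorem~\ref{t.C} for each of the three classes in Theorem~\ref{t.class} below. That these classes exhaust all cases rests on \cite{HP} and on the preprint \cite{FP} of Fenley and Potrie.
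\end{enumerate}
\end{Remark}

\subsection{Examples and ideas of the proofs}

\subsubsection{Derived from Anosov diffeomorphisms}
The failure of the invariance principle observed in \cite{TZ} occurs for an atomic disintegration. Theorem~\ref{t.B} shows that atoms are the only obstruction. Our method also recovers the main theorem of \cite{TZ}; see Remark~\ref{r.DA}.

\subsubsection{Anomalous diffeomorphisms}
No finite lift of an iterate of the conservative anomalous examples on unit tangent bundles in \cite{BGP,BGHP} is homotopic to the identity. By Corollary~\ref{c.nonsolv}, every smooth conservative partially hyperbolic map in their homotopy classes has atomic center disintegration. This holds whether or not the map is coherent and whatever its center exponent.

\subsubsection{Quasi-isometric center}
The following consequence contains the continuous form of the dichotomy of \cite{AVW1,AVW2}.

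\begin{Corollary}\label{c.qi}
Let $f$ be as in Theorem~\ref{t.B}, with no assumption on $\lambda^c(m)$. Suppose that the lengths of $f^n(\gamma)$ are uniformly bounded, over all $n\in\ZZ$ and all center arcs $\gamma$ of length one. Then either the center disintegration of $m$ is atomic, or $f$ commutes with a continuous $m$-preserving flow whose orbits are the center leaves.
\end{Corollary}

In general, the second case of Theorem~\ref{t.B} gives an invariant affine structure on the center leaves. We have not been able to decide the following.

\begin{Question}
If $\dim M\geq4$, does the second case of Theorem~\ref{t.B} always yield a center flow commuting with $f$?
\end{Question}

\subsubsection{The proofs}
If $\nu_x$ has no atoms, we use it to measure length along the leaf. In this parameter $f$ is affine on entire leaves. Zero center exponent implies that the logarithms of the slopes grow sublinearly; this is a form of the vanishing of center entropy proved in \cite{TZ}. They therefore form a recurrent cocycle, as in \cite{At,Sch}. At the recurrence times $f^n$ is bounded on compact parts of the leaf, and this replaces the quasi-isometric hypothesis. One can then argue as in the product lemma of Einsiedler and Katok \cite{EK}; see also \cite{Li}.

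For volume, Theorem~\ref{t.A} implies that almost every center holonomy preserves the unstable conditional measures. This is a closed condition, and accessibility spreads it to all center holonomies. The idea of producing a flow from the center measures, and the use of Journ\'e's theorem to show that it is smooth, come from \cite{AVW1}.

\section{Preliminaries}

\subsection{Leafwise measures}\label{s.leafwise}
Let $\varphi$ be a continuous flow without fixed points on a compact metric space $N$, and let $\nu$ be a probability measure on $N$. The conditional measures of $\nu$ in flow boxes patch together into a measurable family of Radon measures $\nu_x$ on $\RR$; see \cite{Li,AVW1}. On a closed orbit $\nu_x$ is periodic. We have $0\in\supp\nu_x$, and we normalize so that $\nu_x([-1,1])=1$. We use three properties.
\begin{itemize}
\item[(L1)] There is a set of full measure such that, if $x$ and $\varphi_tx$ belong to it, then $\nu_{\varphi_tx}$ is proportional to the translate of $\nu_x$ by $-t$.
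\item[(L2)] A Borel set $E$ is null if and only if $\nu_x\{t:\varphi_tx\in E\}=0$ for a.e.\ $x$.
\item[(L3)] For a.e.\ $x$, the masses $\nu_x((-\infty,0])$ and $\nu_x([0,\infty))$ are both finite or both infinite.
\end{itemize}
To see (L3), take a Borel cross-section with return map $T$ and return times bounded away from $0$ and $\infty$. Let $\mu$ be the projection of $\nu$ to the section, $\mu'=\sum_k2^{-|k|}T^k_*\mu$ and $w=d\mu/d\mu'$. The leafwise mass of the arc from $T^kz$ to $T^{k+1}z$ is proportional to $w(T^kz)\,\frac{d\mu'\circ T^k}{d\mu'}(z)$. Almost everywhere on $\{w>0\}$, the sum of these numbers over $k\ge0$ diverges exactly on the conservative part of $T$. This part is the same for $T$ and $T^{-1}$; see \cite{Kr}.

\subsection{Holonomies and strong foliations}\label{s.hol}
Let $f$ be dynamically coherent and $y\in\cF^u(x)$. The \emph{unstable holonomy} from $x$ to $y$ on an interval $I\ni0$ is a continuous map $H=H_{x,y}:I\to\RR$ such that $H(0)=0$ and $\varphi_{H(t)}y\in\cF^u(\varphi_tx)$, at a leaf distance which is continuous in $t$. Where it exists, it is unique and increasing. It exists for small $I$ and depends continuously on $(x,y)$. Given $R$, it is defined on $[-R,R]$ and uniformly close to the identity as soon as the leaf distance $d^u(x,y)$ is small enough. Holonomies are compatible with composition and with $f$. Stable holonomies are defined in the same way.

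A \emph{$u$-box} centered at $p$ is a small open neighborhood with coordinates $(t,a,b)$, where $|t|<r$, $a\in\cF^s_r(p)$ and $b\in\cF^u_r(p)$. The point $(t,a,b)$ is reached from $\varphi_tp$ by moving along $\cF^s$ to $\cF^{cu}_{loc}(a)$, and then along $\cF^u$ to $\cF^{cs}_{loc}(b)$. Center plaques are given by fixing $(a,b)$, and unstable plaques by fixing $(t,a)$. Exchanging $s$ and $u$ defines \emph{$s$-boxes}.

\begin{Lemma}[\cite{LS,Y}]\label{l.partition}
For every invariant measure of a $C^1$ partially hyperbolic $f$, there is a measurable partition $\xi$ such that $f^{-1}\xi$ refines $\xi$, the atoms are uniformly bounded subsets of unstable leaves, and $\xi(x)$ is a neighborhood of $x$ in $\cF^u(x)$ for a.e.\ $x$.
\end{Lemma}

\begin{Theorem}\label{t.facts}
Let $f$ be $C^2$, partially hyperbolic with one-dimensional center, and preserve a smooth volume $m$.
\begin{enumerate}
\item \cite{PS} The strong foliations are absolutely continuous, with continuous positive Jacobians. The conditional measure of $m$ on $\cF^u(x)$ is proportional to the measure $m^u_x$ whose density at $y$, with respect to leaf volume, is $\prod_{k\geq1}\operatorname{Jac}^uf(f^{-k}x)/\operatorname{Jac}^uf(f^{-k}y)$. This family is defined and continuous on all of $M$. There is an analogous family $m^s_x$.
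\item \cite{PSW} If $f$ is dynamically coherent, then $\cF^s$ and $\cF^u$ are $C^1$ inside the leaves of $\cF^{cs}$ and $\cF^{cu}$, and $H'_{x,y}(t)$ is continuous in $(x,y,t)$.
\item \cite{BW,HHU,W} If $f$ is accessible, then $m$ is ergodic, and any two points are joined by an $su$-path with a uniformly bounded number of legs of uniformly bounded length. Moreover, a H\"older function which is a measurable coboundary is a continuous coboundary.
\end{enumerate}
\end{Theorem}

Accessibility passes to iterates and to connected finite covers.

\subsection{Partially hyperbolic diffeomorphisms in dimension three}\label{s.dim3}

\begin{Theorem}[\cite{HP,FP}]\label{t.class}
Let $f$ be a conservative partially hyperbolic diffeomorphism of a closed $3$-manifold $M$. Up to a finite cover and an iterate, one of the following holds:
\begin{itemize}
\item[(a)] $M=\TT^3$ and $f$ is DA;
\item[(b)] $f$ is dynamically coherent and $\cF^c$ is a circle bundle;
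\item[(c)] $f$ is a strong collapsed Anosov flow, modelled on a transitive Anosov flow.
\end{itemize}
If $\pi_1(M)$ is not virtually solvable, then (c) holds and $f$ is accessible.
\end{Theorem}

We describe case (c) following \cite{BFP}, assuming that the three bundles have invariant orientations. There are two invariant \emph{branching foliations} \cite{BI}. These are closed families of complete surfaces covering $M$, tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$, whose members may touch but do not cross. We call their lifts to the universal cover $cs$-leaves and $cu$-leaves. The $cs$-leaves are properly embedded planes saturated by stable leaves, and they form a second countable $1$-manifold. Each meets an unstable leaf at most once. Those meeting a given unstable arc form an interval, which maps monotonically and continuously onto the arc. The symmetric statements hold for $cu$-leaves. A \emph{center leaf} consists of a $cs$-leaf, a $cu$-leaf and a component of their intersection.

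Let $N$ be the space of center leaves with a marked point, modulo deck transformations. Let $\pi:N\to M$ give the marked point, let $\varphi$ move it at unit speed, and let $g:N\to N$ be induced by $f$. In case (c) there is a transitive Anosov flow on $M$ and a map $h$, homotopic to the identity, which immerses its orbits onto center leaves and sends its weak stable and weak unstable leaves to $cs$- and $cu$-leaves. In the universal cover, $h$ induces a homeomorphism from the space of orbits to the space of center leaves \cite{BFP}. Hence $x\mapsto(h(\text{orbit of }x),h(x))$ is a homeomorphism onto $N$. What we use is the following consequence.
\begin{quote}
The flow $\varphi$ on $N$ is orbit equivalent to a transitive Anosov flow, whose weak stable (unstable) leaves are obtained by fixing the $cs$-leaf (the $cu$-leaf).
\end{quote}

Call $x\in N$ \emph{regular} if $\pi(x)$ lies on only one $cs$-leaf and only one $cu$-leaf, so that $\pi^{-1}(\pi x)=\{x\}$. A point lying on two $cs$-leaves lies on all the leaves between them, hence on a member of a fixed countable dense family of leaves. The same holds for $cu$-leaves. So the non-regular points project to a set of zero volume, and $m$ lifts to a unique measure $\nu$ on $N$, with $(g,\nu)$ isomorphic to $(f,m)$. By the center disintegration of $m$ we mean the family $\nu_x$. If no leaves merge, this is the usual notion.

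\section{Recurrence of the center measures: Proof of Theorem~\ref{t.A}}

The first three lemmas hold in the setting of Section~\ref{s.leafwise}. We suppose given a homeomorphism $g$ of $N$ and a continuous function $\theta$ such that
$$g(\varphi_tx)=\varphi_{F_x(t)}(gx),\qquad F_x(t)=\int_0^te^{\theta(\varphi_sx)}\,ds.$$
We suppose that $\nu$ is $g$-invariant and ergodic, and put $\lambda=\int\theta\,d\nu$. In the applications $\theta=\log\|Df|_{E^c}\|$, so $\lambda$ is the center exponent. Let $F^n_x$ be the map of $\RR$ associated in the same way to $g^n$. By uniqueness of conditional measures, there is an additive cocycle $c_n$, $n\in\ZZ$, with
\begin{equation}\label{e.c}
\nu_{g^nx}(F^n_xI)=e^{c_n(x)}\,\nu_x(I)\qquad\text{for every interval }I.
\end{equation}

\begin{Lemma}\label{l.types}
One of the following holds for a.e.\ $x$:
\begin{itemize}
\item[(i)] $\nu_x=\delta_0$;
\item[(ii)] $\nu_x$ is proportional to the counting measure of a discrete set which is unbounded in both directions;
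\item[(iii)] $\nu_x$ has no atoms, and both half-lines have infinite mass.
\end{itemize}
\end{Lemma}
\begin{proof}
Suppose that $\nu_x$ is finite. The function $\nu_x((-\infty,0])/\nu_x(\RR)$ is $g$-invariant, hence constant. By (L1) and (L2), the distribution function of $\nu_x$ is then constant $\nu_x$-almost everywhere, which gives (i).

Otherwise both half-lines have infinite mass, by (L3). The set $\{x:\nu_x\{0\}>0\}$ is invariant. If it is null, we get (iii). If not, $\nu_x$ is purely atomic. For an atom $t$, let $t^+$ and $t^-$ be the nearest atoms to the right and to the left that are at least as heavy as $t$. Their existence, and the ratios $\kappa^\pm=\nu_x\{t^\pm\}/\nu_x\{t\}$, are $g$-invariant. So they are the same for all atoms of almost all leaves.

If $t^-$ never exists, the masses increase strictly from left to right. Then $t^+$ is the atom following $t$ and $\kappa^+>1$, so the left half-line has finite mass, which is false. Thus $t^-$ exists, and similarly $t^+$ does. Suppose for instance that $\kappa^-\le\kappa^+$. If $\kappa^->1$, then $(t^-)^+=t^+$, and so $\kappa^+=\kappa^+/\kappa^-$, which is absurd. Hence $\kappa^-=1$. Then $(t^-)^+=t$ and $\kappa^+=1$. Iterating $t\mapsto t^\pm$, we see that no atom is heavier than another. This gives (ii).
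\end{proof}

\begin{Lemma}\label{l.rec}
Suppose that $\lambda=0$ and $\nu(K)>0$. For a.e.\ $x\in K$ there are infinitely many $n>0$ with $g^{-n}x\in K$ and $|c_{-n}(x)|\leq1$.
\end{Lemma}
\begin{proof}
Fix $\e>0$, and take $r\leq1$ such that $\theta$ varies by less than $\e$ on orbit arcs of length $r$. For a.e.\ $x$ there is $C$ with $\sum_{j<k}\theta(g^jx)\leq C+\e k$ for all $k\geq0$. For large $n$, induction on $k\leq n$ gives $|F^k_x(\pm e^{-3\e n})|\leq e^{C+2\e k-3\e n}\leq r$.

A Radon measure on $\RR$ gives mass at least $s^2$ to the interval of radius $s$ around almost every point, for all small $s$. So \eqref{e.c} yields $1\geq e^{c_n(x)}e^{-6\e n}$ for large $n$. Hence $\limsup c_n/n\leq0$ almost everywhere, and likewise $\limsup c_{-n}/n\le0$. As $c_{-n}\circ g^n=-c_n$, it follows that $c_{-n}/n\to0$ in probability.

If the lemma fails, there are $n_0$ and a set $E$ of measure $\alpha>0$ such that $|c_{-n}(x)|>1$ whenever $n\geq n_0$ and $x,g^{-n}x\in E$. By the ergodic theorem and the previous paragraph, for large $L$ some $x$ has at least $\alpha L/2$ times $n\leq L$ with $g^{-n}x\in E$ and $|c_{-n}(x)|\leq\alpha L/(8n_0)$. Keep every $n_0$-th of these times. By the cocycle identity, the corresponding values $c_{-n}(x)$ are more than $1$ apart. We get at least $\alpha L/(2n_0)$ such values in an interval of length $\alpha L/(4n_0)$, which is impossible for large $L$.
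\end{proof}

\begin{Lemma}\label{l.growth}
Suppose that $\lambda>0$ and that the $\nu_x$ have no atoms. For every $\e>0$ there is $\kappa>0$ such that $\nu\{c_n\geq\kappa n\}>1-\e$ for all large $n$.
\end{Lemma}
\begin{proof}
We may assume $\e<1$. The induction in the previous proof shows that, for a.e.\ $z$, the maps $F^{-n}_z$ shrink some neighborhood of $0$ to a point. Choose $r>0$ and a compact set $K$ with $\nu(K)>1-\e/3$ such that, uniformly for $z\in K$, the length of $F^{-n}_z[-r,r]$ tends to $0$, the mass $\nu_z([-r,r])$ is bounded below, and $\nu_z([-s,s])\to0$ as $s\to0$.

By \eqref{e.c} there is $n_0$ such that $c_n(x)\geq1$ whenever $n\geq n_0$ and $x,g^nx\in K$. For large $n$, with probability greater than $1-\e$, the points $x$, $g^nx$ and at least half of the intermediate iterates lie in $K$. Cutting the orbit at visits to $K$ which are at least $n_0$ apart gives $c_n(x)\geq n/(2n_0)-2$.
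\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Take $N=M$ and $g=f$. By (L1), cases (i) and (ii) of Lemma~\ref{l.types} give the first alternative. Assume (iii). For $y\in\cF^u(x)$, write $x\sim y$ if $H_{x,y}$ is a homeomorphism of $\RR$ sending $\nu_x$ to a multiple of $\nu_y$. On an invariant set of full measure, this is an $f$-invariant equivalence relation.

Fix $\e>0$. By Lusin's theorem there is a compact set $K$ with $\nu(K)>1-\e$ on which (iii) holds and $z\mapsto\nu_z$ is vaguely continuous. As there are no atoms, the function $(z,s,t)\mapsto\nu_z([s,t])$ is continuous for $z\in K$. By compactness, $\nu_z([0,t])$ and $\nu_z([-t,0])$ tend to infinity with $t$, uniformly on $K$.

\begin{Claim}\label{cl.hopf}
Let $y\in\cF^u(x)$. Suppose that for infinitely many $n>0$ the points $x_n=f^{-n}x$ and $y_n=f^{-n}y$ lie in $K$ and $|c_{-n}(x)|\leq1$. Then $x\sim y$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.hopf}]
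Consider only these $n$, and fix $R\geq1$. The interval $F^{-n}_x[-R,R]$ contains $0$ and has $\nu_{x_n}$-mass at most $e\,\nu_x([-R,R])$. So it lies in an interval $[-R',R']$ independent of $n$. Since $d^u(x_n,y_n)\to0$, the holonomy $H_n=H_{x_n,y_n}$ is defined on $[-R',R']$ for large $n$ and tends to the identity. Therefore $H=H_{x,y}$ is defined on $[-R,R]$, by the relation $F^{-n}_y\circ H=H_n\circ F^{-n}_x$. As $R$ is arbitrary, $H$ is defined on $\RR$.

For each compact interval $I$, uniform continuity gives
$$e^{c_{-n}(y)}\nu_y(HI)=\nu_{y_n}(H_nF^{-n}_xI)=\nu_{x_n}(F^{-n}_xI)+o(1)=e^{c_{-n}(x)}\nu_x(I)+o(1).$$
Taking $I=[-1,1]$ shows that $e^{c_{-n}(y)-c_{-n}(x)}$ has a limit $\kappa\in(0,\infty)$. Then $\kappa\,\nu_y(HI)=\nu_x(I)$ for every $I$. In particular, the image of each half-line has infinite $\nu_y$-mass, so $H$ is onto.
\end{proof}

Let $\xi$ be given by Lemma~\ref{l.partition}, with conditional measures $\nu^\xi_x$. The partitions $f^{-n}\xi$ increase to the partition into points. By martingale convergence, there are $n_0$ and $K'\subset K$ with $\nu(K')>1-2\e$ such that $\mathbb E(1_K\mid f^{-n}\xi)>1-\e$ on $K'$ for all $n\geq n_0$. Thus, if $n\ge n_0$ and $f^{-n}x\in K'$,
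$$\nu^\xi_x\{y:f^{-n}y\in K\}=\mathbb E(1_K\mid f^{-n}\xi)(f^{-n}x)>1-\e.$$
By Lemma~\ref{l.rec}, a.e.\ $x\in K'$ has infinitely many such $n$ with $|c_{-n}(x)|\leq1$. The set of $y$ for which $f^{-n}y\in K$ for infinitely many of these $n$ has $\nu_x^\xi$-measure at least $1-\e$. Apply Claim~\ref{cl.hopf} and let $\e\to0$. We find that the set
$$X_1=\{x: x\sim y\text{ for }\nu^\xi_x\text{-a.e.\ }y\}$$
has full measure. Two points of $X_1$ in the same atom of $\xi$ are equivalent.

Let $X^u$ be the set of points whose orbit lies in $X_1$ and whose backward orbit, for some $r>0$, visits $\{z:\cF^u_r(z)\subset\xi(z)\}$ infinitely often. It has full measure. If $x,y\in X^u$ lie on the same unstable leaf, then $f^{-n}x$ and $f^{-n}y$ lie in the same atom for some $n$, so $x\sim y$. The same argument for $f^{-1}$ gives a set $X^s$, and we take $X=X^u\cap X^s$.
\end{proof}

\begin{Remark}\label{r.DA}
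Suppose $\lambda^c(\nu)=0$. In cases (ii) and (iii) of Lemma~\ref{l.types}, every compact arc of a typical center leaf has iterates of bounded length along some sequence $n\to+\infty$ and along some sequence $n\to-\infty$. For (iii) this was shown above. For (ii), apply Poincar\'e recurrence to the positions of the atoms. For a DA map, a long center arc projects to a non-trivial center segment of the linear model, so this cannot happen. Hence (i) holds, which is the theorem of \cite{TZ}.
\end{Remark}

\section{Absolute continuity of the center foliation: Proof of Theorem~\ref{t.B}}\label{s.B}

\begin{proof}[Proof of Theorem~\ref{t.B}]
The volume is ergodic. Assume that its disintegration is not atomic, so that the second alternative of Theorem~\ref{t.A} holds. Let $Z\subset M\times\RR$ be the support of the measure $dm_x(t)\,dm(x)$. Shrinking $X$, we may assume that $\{x\}\times\supp m_x\subset Z$ for all $x\in X$.

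For $x=(t,a,b)$ in a $u$-box, restrict $m^u_x$ to the unstable plaque of $x$, normalize it to a probability, and read it in the coordinate $b$. Call the result $\mu(x)=\mu_{t,a}$. It depends continuously on $(t,a)$. We will show that it does not depend on $t$.

\begin{Claim}\label{cl.commute}
If $(x,\tau)\in Z$ and the center arc from $x$ to $\varphi_\tau x$ lies in a $u$-box $B$, then $\mu(\varphi_\tau x)=\mu(x)$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.commute}]
Let $P_c$ and $P_u$ be the conditional expectations on $L^2(B,m)$ with respect to the partitions into center plaques and unstable plaques. By Theorem~\ref{t.A}, two points of $X$ on the same unstable plaque have the same center conditional measure, when read in the coordinate $t$. So $P_c$ sends functions of $(t,a)$ to functions of $(t,a)$. That is, $P_cP_u=P_uP_cP_u$. Taking adjoints gives $P_uP_c=P_cP_u$.

It follows that $P_u$ sends each bounded continuous function $w(b)$ to a function of $(a,b)$, up to a null set. But $P_uw(x)=\int w\,d\mu(x)$. Using countably many $w$, we obtain the claimed equality for almost every $(x,\tau)$. By continuity it holds on $Z$.
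\end{proof}

Let $A$ be the set of $x$ such that $\{\tau:(x,\tau)\in Z\}$ accumulates at $0$ from both sides.

\begin{Claim}\label{cl.A}
$A=M$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.A}]
A closed subset of $\RR$ has only countably many points that are isolated on one side. As the $m_x$ have no atoms, $A$ has full measure. By accessibility, it suffices to show that $A$ is saturated by stable and unstable leaves.

Let $x\in A$, $y\in\cF^u(x)$ and $(x,\tau)\in Z$ with $\tau$ small. Approximate $(x,\tau)$ by pairs $(x_k,\tau_k)$ such that $x_k\in X$, $\tau_k\in\supp m_{x_k}$ and $X$ has full $m^u_{x_k}$-measure. Since $y\in\supp m^u_x$ and the family $m^u$ is continuous, there are points $y_k\in X\cap\cF^u(x_k)$, at bounded leaf distance from $x_k$, which converge to $y$. By Theorem~\ref{t.A}, $H_{x_k,y_k}(\tau_k)\in\supp m_{y_k}$. Passing to the limit gives $(y,H_{x,y}(\tau))\in Z$. Hence $y\in A$. The stable case is the same.
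\end{proof}

Fix $a$ and $t_0$ in a $u$-box. The set $\{t:\mu_{t,a}=\mu_{t_0,a}\}$ is closed. By the two claims, it accumulates on each of its points from both sides. So it is the whole interval, and $\mu_{t,a}=\mu_a$ is independent of $t$. The same holds in $s$-boxes. In other words:
\begin{equation}\label{e.aff}
\parbox{0.82\textwidth}{every local center holonomy between unstable leaves multiplies $m^u$ by a constant, and every one between stable leaves multiplies $m^s$ by a constant.}
\end{equation}

We now compute $m$ in a $u$-box centered at $p$. Write $\approx$ for equality of measures up to a continuous positive density. Let $W$ be the center-stable plaque of $p$, with coordinates $(t,a)$. By the first item of Theorem~\ref{t.facts},
$$m\approx\operatorname{Leb}_W(dt,da)\,\mu_a(db).$$
By the second item, $\operatorname{Leb}_W\approx dt\,\sigma_t(da)$, where $\sigma_t$ is the normalized restriction of $m^s$ to the stable plaque of $\varphi_tp$. By \eqref{e.aff}, $\sigma_t=\sigma$ is independent of $t$. Therefore
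$$m\approx dt\,\sigma(da)\,\mu_a(db).$$
On each center plaque, $t$ is related to arclength by a stable holonomy followed by an unstable one. Their derivatives are continuous and positive on the box. So the conditional measures on center plaques are given by a continuous positive function on the box, times arclength.

On the overlap of two boxes, the ratio of these functions is locally constant along almost every center plaque, and so along every one. Multiplying ratios along an orbit, we obtain a continuous positive function $\rho$ with
$$\rho(x,0)=1,\qquad\rho(x,t+s)=\rho(x,t)\,\rho(\varphi_tx,s),$$
and $m_x\propto\rho(x,t)\,dt$ for a.e.\ $x$. Invariance under $f$ and under holonomies holds on dense sets of points and of pairs of points, so it holds everywhere. Explicitly,
\begin{gather}
\int_0^{F^n_x(t)}\rho(f^nx,s)\,ds=\|Df^n|_{E^c(x)}\|\int_0^t\rho(x,s)\,ds,\label{e.rhof}\\
\rho(y,H(t))\,H'(t)=H'(0)\,\rho(x,t),\qquad H=H_{x,y}.\label{e.rhoH}
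\end{gather}
This proves the theorem.
\end{proof}

\begin{Lemma}\label{l.flow}
In the second case of Theorem~\ref{t.B}, suppose that $\|Df^n|_{E^c}\|$ is bounded uniformly in $n\in\ZZ$. Then a continuous time change $\psi$ of $\varphi$ preserves $m$ and commutes with $f$ and with the stable and unstable holonomies.
\end{Lemma}
\begin{proof}
The function $v=\limsup_{n\to+\infty}\log\|Df^n|_{E^c}\|$ is bounded and satisfies $v-v\circ f=\log\|Df|_{E^c}\|$. By Theorem~\ref{t.facts}, we may replace it by a continuous solution. The metric $e^v\|\cdot\|$ on $E^c$ is $f$-invariant. Let $\psi$ be the flow along $\cF^c$ with unit speed for this metric. It commutes with $f$.

In this metric, the derivative of a holonomy does not change under iteration, and it tends to $1$ as the two points approach each other. So it equals $1$, and $\psi$ commutes with holonomies.

By (L2), and because $m_x$ is equivalent to Lebesgue measure, $\psi_t$ preserves the null sets of $m$. Thus $(\psi_t)_*m$ is an $f$-invariant probability which is absolutely continuous with respect to $m$. It equals $m$ by ergodicity.
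\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.qi}]
There is $C$ with $F^n_x[-1,1]\subset[-C,C]$ for all $x$ and $n$. So $e^{c_n(x)}\leq m_{f^nx}([-C,C])$, and the distribution of the right-hand side does not depend on $n$. If the disintegration is not atomic, Lemma~\ref{l.growth} applied to $f$ and to $f^{-1}$ forces $\lambda^c(m)=0$. Then Theorem~\ref{t.B} applies, and \eqref{e.rhof} with $t=1$ bounds $\|Df^n|_{E^c}\|$. Lemma~\ref{l.flow} provides the flow.
\end{proof}

\section{Rigidity in dimension three: Proof of Theorem~\ref{t.C}}

Until the last subsection, $f$ is as in Theorem~\ref{t.C} and belongs to case (c) of Theorem~\ref{t.class}. We use the objects $N,\pi,\varphi,g,\nu$ of Section~\ref{s.dim3}, to which Lemmas~\ref{l.types}--\ref{l.growth} apply. \emph{We assume that the measures $\nu_x$ have no atoms.}

We first lift the strong foliations to $N$. Working in the universal cover, let $\cW^u(x)$ be the set of points which have the same $cu$-leaf as $x$ and project into $\cF^u(\pi x)$. It is a line, parametrized by the $cs$-leaves that meet $\cF^u(\pi x)$, and $\pi$ maps it monotonically onto $\cF^u(\pi x)$. These lines form a $g$-invariant topological foliation of $N$, transverse to $\varphi$ inside the weak unstable leaves. Define $\cW^s$ in the same way.

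Holonomies and boxes are defined as in Section~\ref{s.hol}. For a box centered at $x_0$, we let $a$ range over \emph{all} $cu$-leaves meeting $\cF^s_r(\pi x_0)$, and $b$ over \emph{all} $cs$-leaves meeting $\cF^u_r(\pi x_0)$. Thus a box contains the preimage of a neighborhood of $\pi x_0$, and the unstable plaques of a $u$-box project to arcs of length comparable to $r$.

Pulling back $m^u$ by the monotone maps $\pi|_{\cW^u(x)}$ gives a continuous family of non-atomic measures on the leaves of $\cW^u$, still denoted by $m^u_x$. They are the conditional measures of $\nu$. The gaps in their supports are the intervals collapsed by $\pi$. The same applies to $m^s$. Therefore:
\begin{equation}\label{e.reg}
\parbox{0.82\textwidth}{$x$ is regular if and only if $m^u_x$ and $m^s_x$ give positive mass to every one-sided neighborhood of $x$.}
\end{equation}

Fix a metric on $N$, and let $U_r(z)$ be the component of $z$ in $\cW^u(z)\cap B(z,r)$, for the leaf topology. Orbits in a local weak unstable leaf of an Anosov flow converge uniformly in the past. So there is $\delta>0$ such that for every $\delta'>0$ there is $T>0$ with the following property:
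\begin{equation}\label{e.anosov}
\parbox{0.82\textwidth}{in the universal cover, if $t\geq T$, then every orbit that meets $U_\delta(\varphi_tz)$ also meets $U_{\delta'}(z)$.}
\end{equation}

\subsection{The center exponent vanishes}

\begin{Proposition}\label{p.zero}
$\lambda^c(m)=0$.
\end{Proposition}
\begin{proof}
Suppose not. Replacing $f$ by $f^{-1}$ and reversing the flow if necessary, we may assume $\lambda^c(m)>0$. Fix a $u$-box $B$ and a much smaller box $B'$ with the same center. Put $\e=\nu(B')/10>0$.

For a $cu$-leaf $a$ of $B$ and an interval $I$ of values of $b$, let $|I|_a$ be the area of $\pi\{(t,a,b)\in B:b\in I\}$ in the surface $a$. The regions corresponding to disjoint intervals overlap only within a center curve, so their areas add up.

Cutting finitely many $u$-boxes into small pieces, we obtain a measurable partition $\eta$ of $N$ whose atoms lie in $\cW^u$-arcs of diameter less than $\delta/2$ and whose conditional measures have no atoms. By dominated convergence, we can choose $\delta'<\delta/2$ such that any measurable set meeting each atom of $\eta$ in a set of diameter at most $2\delta'$ has measure less than $\e$. Let $T$ be given by \eqref{e.anosov}.

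For $x\in B'$, $r\in\{\delta,\delta'\}$ and $n$ large, the arc $g^{-n}U_r(g^nx)$ has a very short projection to $M$. So it lies in the unstable plaque of $x$ in $B$. Let $I_n(x,r)$ be its set of $b$-coordinates. Call $x=(t,a,b)\in B'$ \emph{$n$-concentrated} if
$$|I_n(x,\delta')|_a>\tfrac12\,|I_n(x,\delta)|_a.$$

\begin{Claim}\label{cl.conc}
The set of $n$-concentrated points has measure less than $\e$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.conc}]
Let $x,y\in B'$ be such that $g^nx$ and $g^ny$ lie in one atom of $\eta$, at distance greater than $2\delta'$. Then $x$ and $y$ lie in one unstable plaque. The intervals $I_n(x,\delta')$ and $I_n(y,\delta')$ are disjoint, and both are contained in $I_n(x,\delta)\cap I_n(y,\delta)$. So $x$ and $y$ cannot both be $n$-concentrated. The claim follows from the choice of $\delta'$ and the invariance of $\nu$.
\end{proof}

Choose $C$ and a set $K$ with $\nu(K)>1-\e$ such that, for $z\in K$,
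\begin{itemize}
\item the arc $\pi(U_{\delta'}(z))$ has length at least $1/C$, and $\nu_z([-T,T])\leq C$;
\item if $z\in B'$, the center plaque of $z$ in $B$ has $\nu_z$-mass at least $1/C$.
\end{itemize}
Let $\kappa$ be given by Lemma~\ref{l.growth}. Let $E_n$ be the set of $x\in B'\cap K\cap g^{-n}K$ which satisfy $c_n(x)\geq\kappa n$ and are not $n$-concentrated. Then $\nu(E_n)\geq6\e$ for large $n$. We will show that $\nu(E_n)\to0$.

For $x\in E_n$, the unstable arc $\pi(g^{-n}U_{\delta'}(g^nx))$ has length at least $C^{-1}\|Df\|^{-n}$. The region between the center curves through its endpoints contains a disc of comparable radius. So there is $C_1$ such that $|I_n(x,\delta')|_a\geq e^{-C_1n}$ for large $n$.

Let $x_1<\dots<x_k$ be points of $E_n$ on one center plaque, whose images under $g^n$ are at least $T$ apart along the orbit. By \eqref{e.anosov}, $I_n(x_{j+1},\delta)\subset I_n(x_j,\delta')$. Since $x_{j+1}$ is not $n$-concentrated,
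$$|I_n(x_{j+1},\delta')|_a\leq\tfrac12\,|I_n(x_j,\delta')|_a.$$
Hence $k\leq C_2n$, for a constant $C_2$. Take such a family with $k$ maximal. The part of $E_n$ in the plaque is covered by the arcs $g^{-n}\big(\varphi_{[-T,T]}(g^nx_j)\big)$. By \eqref{e.c}, each of them has conditional measure at most $C^2e^{-\kappa n}$ in the plaque. Integrating over plaques gives $\nu(E_n)\leq C^2C_2\,n\,e^{-\kappa n}$, a contradiction.
\end{proof}

\subsection{The leaves do not merge}

\begin{Proposition}\label{p.coherent}
Every point of $N$ is regular. Thus $\pi$ is a homeomorphism and $f$ is dynamically coherent.
\end{Proposition}
\begin{proof}
We first carry the second alternative of Theorem~\ref{t.A} over to $(N,g,\nu)$ and the foliations $\cW^s,\cW^u$. Discard the non-regular points, pull back $\xi$ by $\pi$, and take the compact set $K$ to consist of regular points. Uniform contraction is used on $N$ only in Claim~\ref{cl.hopf}, where we need the $\cW^u$-arc from $x_n$ to $y_n$ to shrink. Its projection shrinks, and every limit of the $x_n$ is regular, so the arc does shrink. The rest of the proof is unchanged.

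Define $Z\subset N\times\RR$, $\mu$ and $A\subset N$ as in Section~\ref{s.B}. Claim~\ref{cl.commute} holds with the same proof. The proof of Claim~\ref{cl.A} shows that $A\neq\emptyset$, and that $x\in A$ implies $\supp m^u_x\cup\supp m^s_x\subset A$. These supports project onto $\cF^u(\pi x)$ and $\cF^s(\pi x)$. By accessibility $\pi(A)=M$. Hence $A$ contains every regular point.

Let $x$ be regular, and consider an open orbit arc around $x$ contained in a $u$-box and in an $s$-box. Let $S$ be the set of points of the arc at which the normalized unstable and stable plaque measures are both the same as at $x$. This set is closed in the arc. By \eqref{e.reg} it consists of regular points, so $S\subset A$. By Claim~\ref{cl.commute} and its stable version, $S$ accumulates on each of its points from both sides. So $S$ is the whole arc. Such arcs can be taken of uniform length, and thus the whole orbit of $x$ is regular. As in Section~\ref{s.B}, we conclude that $\mu_{t,a}$ is independent of $t$ whenever the plaque $a$ of a $u$-box contains a regular point.

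Now let $L$ and $L'$ be $cs$-leaves through a point $p$, and take a $u$-box centered over $p$. All but countably many points of $\cF^s(p)$ lie on a single $cu$-leaf. Choose such a point $q$ near $p$, and call its $cu$-leaf $a$. Similarly, choose $q'\in\cF^u(q)$ near $q$ lying on a single $cs$-leaf. Every $cu$-leaf through $q'$ contains $q$, so $q'$ is the projection of a regular point of the plaque $a$.

As $q\in L\cap L'$, the interval between $L$ and $L'$ has zero $\mu_{t,a}$-measure at the height $t$ of $q$. It therefore has zero measure for every $t$. So $L\cap L'$ contains a center arc around $q$. The stable saturation of this arc is a neighborhood of $p$ in both $L$ and $L'$. Hence $L\cap L'$ is open and closed in each leaf, and $L=L'$. The argument for $cu$-leaves is symmetric.
\end{proof}

\subsection{The center derivative is bounded}

From now on we identify $N$ with $M$. By the two propositions, the second case of Theorem~\ref{t.B} holds, together with \eqref{e.aff}, \eqref{e.rhof} and \eqref{e.rhoH}.

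\begin{Proposition}\label{p.bounded}
$\|Df^n|_{E^c}\|$ is bounded uniformly in $n\in\ZZ$.
\end{Proposition}
\begin{proof}
Parametrize $\cF^u(x)$ by signed $m^u_x$-mass, as $b\mapsto u_x(b)$. In these parameters $f^n$ is multiplication by $\|Df^n|_{E^u(x)}\|$, so $b$ ranges over all of $\RR$. By \eqref{e.aff}, the center holonomy from $\cF^u(x)$ to $\cF^u(\varphi_tx)$ is given near $0$ by $b\mapsto J(x,t)\,b$, where $J$ is a continuous positive multiplicative cocycle over $\varphi$.

\begin{Claim}\label{cl.complete}
Every stable or unstable holonomy extends to a homeomorphism of $\RR$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.complete}]
Fix $x$ and $R$, and consider the curves $\gamma_b(t)=u_{\varphi_tx}(J(x,t)b)$ for $|t|\leq R$. For small $b$, the curve $\gamma_b$ lies in a center leaf. If this holds for all $b\in[0,b_0)$, then it holds for $b_0$ by continuity. By \eqref{e.aff}, the center holonomies along $\gamma_{b_0}$ are affine in a neighborhood of $b_0$. They agree with multiplication by $J(x,t)$ to the left of $b_0$, and hence also to the right. So the property holds for all $b>0$, and likewise for all $b<0$.

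Thus $H_{x,y}$ is defined on $\RR$ for every $y\in\cF^u(x)$. So is its inverse $H_{y,x}$. The stable case is the same.
\end{proof}

\begin{Claim}\label{cl.rho}
The function $\rho$ is bounded away from $0$ and $\infty$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.rho}]
By Lemma~\ref{l.types}, for a.e.\ $x$ the measure $\rho(x,t)\,dt$ gives infinite mass to both half-lines. By Claim~\ref{cl.complete}, \eqref{e.rhoH} and accessibility, this holds for every $x$. If $y$ is periodic for $\varphi$ with period $\ell$, then $\rho(y,t+\ell)=\rho(y,\ell)\rho(y,t)$. So $\rho(y,\ell)=1$.

Let $x\in M$ and $t>0$. By shadowing and transitivity for the Anosov flow, the arc $\varphi_{[0,t]}x$ is closely followed by an arc $\varphi_{[0,t']}y$ of a closed orbit, whose period $\ell$ differs from $t'$ by a uniformly bounded amount. By the local product structure, after a small adjustment of $y$ and $t'$, the second arc is the image of the first under a stable holonomy followed by an unstable one. The legs of both holonomies are short along the whole arc, so their derivatives are bounded above and below. By \eqref{e.rhoH}, $\rho(x,t)$ is uniformly comparable to $\rho(y,t')$, and hence to $\rho(y,\ell)=1$. The cocycle identity gives the case $t<0$.
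\end{proof}

By \eqref{e.anosov} with $\delta'$ small, there is $T$ such that $J(x,T)\geq2$ for all $x$. So there is $C$ with
\begin{equation}\label{e.J}
t/C-C\leq\log J(x,t)\leq Ct+C\qquad\text{for all }x\text{ and }t\geq0.
\end{equation}
Since $f^n$ conjugates center holonomies to center holonomies,
$$J(f^nx,F^n_x(t))\,\|Df^n|_{E^u(x)}\|=\|Df^n|_{E^u(\varphi_tx)}\|\,J(x,t).$$
Fix $n\in\ZZ$, take logarithms and let $t\to\infty$. By \eqref{e.J}, $\limsup_{t\to\infty} F^n_x(t)/t\leq C^2$. Now \eqref{e.rhof} gives $\|Df^n|_{E^c(x)}\|\leq C^2\sup\rho/\inf\rho$, which is finite by Claim~\ref{cl.rho}.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
Apply Theorem~\ref{t.class}. If the disintegration is atomic, Lemma~\ref{l.types} gives the first item. Suppose it is not. In case (a), \cite{TZ} or Remark~\ref{r.DA} gives $\lambda^c(m)\neq0$, which is the last item. In cases (b) and (c), $f$ is dynamically coherent and satisfies the hypotheses of Lemma~\ref{l.flow}. This follows from the proof of Corollary~\ref{c.qi} in case (b), and from Propositions~\ref{p.zero}, \ref{p.coherent} and~\ref{p.bounded} in case (c). Let $\psi$ be the flow given by that lemma.

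\begin{Claim}\label{cl.smooth}
The flow $\psi$ is $C^\infty$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.smooth}]
As the center derivative is bounded, $f$ is $r$-normally hyperbolic and $r$-bunched for every $r$. So the leaves of $\cF^c$, $\cF^{cs}$ and $\cF^{cu}$ are uniformly $C^\infty$ \cite{HPS}, and so are the holonomies between center leaves along legs of bounded length \cite{PSW}.

Fix $t$. The holonomy along an $su$-path from $x$ to $\psi_tx$ commutes with $\psi$, so it coincides with $\psi_t$ on $\cF^c(x)$. The path can be chosen uniformly bounded, by Theorem~\ref{t.facts}. Hence $\psi_t$ is uniformly $C^\infty$ along $\cF^c$.

On a strong leaf, $\psi_t$ is a center holonomy onto another strong leaf. By \eqref{e.aff} it is affine in the parameters given by $m^u$ or $m^s$. The densities of these measures are uniformly $C^\infty$ along leaves. So $\psi_t$ is uniformly $C^\infty$ along $\cF^u$ and $\cF^s$.

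By Journ\'e's theorem \cite{J}, a map which is uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth. Apply it inside the leaves of $\cF^{cu}$, and then to the pair $\cF^{cu},\cF^s$. This shows that each $\psi_t$ is $C^\infty$. A continuous flow of $C^\infty$ diffeomorphisms is $C^\infty$ \cite{MZ}.
\end{proof}

In case (b), the period of the orbits of $\psi$ is a continuous $f$-invariant function, hence constant. This gives the second item.

In case (c), $\psi$ preserves $E^u$ and $E^s$, and it is an Anosov flow by \eqref{e.J} and its stable version. It remains to show that a power of $f$ belongs to this flow. Fix $p\in M$. For each $n\geq1$, choose $t_n$ such that $G_n=\psi_{t_n}\circ f^n$ satisfies $\|DG_n|_{E^u(p)}\|=1$.

\begin{Claim}\label{cl.G}
The maps $G_n^{\pm1}$ are uniformly Lipschitz.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{cl.G}]
Let $G=G_n$ and $\alpha=\log\|DG|_{E^u}\|$. The map $G$ preserves the three bundles, the volume and the generator of $\psi$. So $\log\|DG|_{E^s}\|=-\alpha+O(1)$, and it suffices to bound $|\alpha|$ independently of $n$.

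Suppose that $|\alpha(x)|\leq D$, and let $y$ lie on a strong leaf of $x$ at distance at most $R$. As $G$ is affine in the mass parameters, the leaf distance from $Gx$ to $Gy$ is bounded in terms of $D$ and $R$. Since $G$ commutes with $f$, we have $\alpha\circ f-\alpha=\chi\circ G-\chi$, where $\chi=\log\|Df|_{E^u}\|$ is H\"older. For $y\in\cF^s(x)$ this gives
$$\alpha(y)-\alpha(x)=\sum_{k\geq0}\big(\chi(f^ky)-\chi(f^kx)\big)-\sum_{k\geq0}\big(\chi(f^kGy)-\chi(f^kGx)\big).$$
For $y\in\cF^u(x)$ there is a similar formula with backward iterates. So $|\alpha(y)|$ is bounded in terms of $D$ and $R$. We have $\alpha(p)=0$, and every point is reached from $p$ by a bounded number of bounded legs. The claim follows.
\end{proof}

By the Arzel\`a--Ascoli theorem, there are $n<n'$ such that $G_n^{-1}G_{n'}$ is as $C^0$-close to the identity as we wish. This map commutes with $\psi$. By expansiveness of Anosov flows, it has the form $x\mapsto\psi_{\tau(x)}x$ with $\tau$ small and continuous. It also commutes with $f$, so $\tau$ is $f$-invariant and hence constant. Thus $f^{n'-n}=\psi_s$ for some $s$, and $s\neq0$ because $f$ has infinite order. Rescaling time gives the third item.
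\end{proof}

Corollary~\ref{c.nonsolv} follows from Theorem~\ref{t.C} and the last sentence of Theorem~\ref{t.class}.

\end{document}
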